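# Random covariance matrices: A sharp Two Moment theorem for individual eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a $p\times n$ matrix with independent entries of mean zero and variance one. The Four Moment theorem of Tao and Vu states that four moments of the entries determine the joint law of finitely many bulk eigenvalues of $\frac1nM^*M$, at the scale of the mean spacing, provided that $10^4$ moments are finite. We find the exact condition for this law to be universal. For i.i.d. entries $\zeta$, real or with $\mathbf E\zeta^2=0$, it agrees asymptotically with the Wishart law if and only if
$$\mathbf E|\zeta|^2\min(|\zeta|^2,n)=o(\sqrt{\log n}).$$
No moment beyond the second has to match, and we determine the order of the error. The proof shows that the entries act on the spectrum through an explicit independent shift.

We also obtain the Four Moment theorem under $4+\delta$ moments, and universality of the bulk correlation functions and gaps under finite variance alone.

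## 1. Introduction

### 1.1. The model

We study the eigenvalues with prescribed labels of the following ensembles.

**Definition 1** (Admissible ensembles). Let $p=p(n)\le n$, with $y:=p/n$ converging to a limit in $(0,1]$. A random $p\times n$ matrix $M=(\zeta_{qr})$ is *admissible* if its entries are independent, have mean zero and variance one, and satisfy
$$\lim_{L\to\infty}\sup_{n,q,r}\mathbf E|\zeta_{qr}|^21_{|\zeta_{qr}|>L}=0.$$
It has *type* $\beta=1$ if the entries are real, and type $\beta=2$ if $\mathbf E\zeta_{qr}^2=0$ for all $q,r$. It is *i.i.d.* if the entries have a common law that does not depend on $n$. We put
$$K=K(M):=\max_{q,r}\mathbf E|\zeta_{qr}|^2\min(|\zeta_{qr}|^2,n).$$

Every i.i.d. matrix with mean zero and variance one is admissible. So is every matrix obeying condition C1 of [TV1] with exponent $C_0>2$, which asks for uniformly bounded $C_0$th moments. One always has $\frac14\le K=o(n)$.

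Let $\lambda_1\le\dots\le\lambda_p$ be the $p$ largest eigenvalues of $W=\frac1nM^*M$. They follow the Marchenko–Pastur density
$$\rho_y(x)=\frac{\sqrt{(\lambda_+-x)(x-\lambda_-)}}{2\pi xy},\qquad \lambda_\pm=(1\pm\sqrt y)^2.$$
Their classical locations $\gamma_i$ are defined by $\int_{\lambda_-}^{\gamma_i}\rho_y=i/p$.

### 1.2. The Two Moment theorem

Fix $k\ge1$ and $0<\varepsilon<\frac12$, and call $i$ a *bulk index* if $\varepsilon p\le i\le(1-\varepsilon)p$. For bulk indices $i_1<\dots<i_k$ write $\Lambda(M):=(n\lambda_{i_1},\dots,n\lambda_{i_k})$. For random vectors $U,U'$, let $d(U,U')$ be the supremum of $|\mathbf EG(U)-\mathbf EG(U')|$ over $1$-Lipschitz functions $G$ with $|G|\le1$. Set
$$\Delta(M,M'):=\max_{i_1<\dots<i_k}d(\Lambda(M),\Lambda(M')).$$

The Four Moment theorem [TV1, Theorem 5] assumes condition C1 with $C_0=10^4$, and that the mixed moments of the real and imaginary parts of corresponding entries match to order four. Up to the value of the exponent, its conclusion is $\Delta(M,M')\le n^{-c}$. Our main theorem removes both hypotheses and identifies the error.

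**Theorem 2** (Two Moment theorem). *Let $M,M'$ be admissible and of the same type.*

(i) *One has $\Delta(M,M')\ll (K(M)+K(M'))/\sqrt{\log n}$.*

(ii) *Suppose that $M,M'$ are i.i.d., with entries $\zeta,\zeta'$ such that $\mathbf E|\zeta'|^4<\infty$ and $\mathbf E|\zeta|^4\ne\mathbf E|\zeta'|^4$. (The moment $\mathbf E|\zeta|^4$ may be infinite.) Then*
$$\Delta(M,M')\asymp\min\Big(1,\frac{K(M)}{\sqrt{\log n}}\Big).$$

*In particular, if $M$ is i.i.d. and $M'$ is Gaussian, then $\Delta(M,M')\to0$ if and only if $K(M)=o(\sqrt{\log n})$.*

A finite fourth moment is therefore sufficient, but not necessary. If $\mathbf P(|\zeta|>s)\asymp s^{-4}(\log s)^{-\sigma}$, universality holds exactly when $\sigma>\frac12$.

Theorem 2 comes from a finer description of $\Lambda(M)$. Let $M^0$ have independent entries, uniform on $\{\pm1\}$ if $\beta=1$ and on the unit circle if $\beta=2$. For $\lambda_-<\gamma<\lambda_+$ define
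$$\psi_\gamma(t):=\int_0^t\frac{\gamma\,dv}{v^2+(1+y-\gamma)v+y},\qquad S(\gamma):=\sum_{q,r}\Big[\psi_\gamma\Big(\frac{|\zeta_{qr}|^2}n\Big)-\psi_\gamma\Big(\frac1n\Big)\Big],$$
and put $\mathbf S:=(S(\gamma_{i_1}),\dots,S(\gamma_{i_k}))$.

**Theorem 3** (Shift formula). *Let $M$ be admissible of type $\beta$, with $K\le n^{1/2-\delta}$ for some fixed $\delta>0$. Take $M^0$ independent of $M$. Then for some $c>0$, uniformly in the bulk indices,*
$$d\big(\Lambda(M),\,\Lambda(M^0)+\mathbf S\big)\le n^{-c}.$$

The hypothesis on $K$ holds under condition C1 with any $C_0>3$.

### 1.3. Applications

Write $\kappa(M):=\frac1{pn}\sum_{q,r}\mathbf E|\zeta_{qr}|^4-1$.

**Corollary 4** (Four Moment theorem with $4+\delta$ moments). *Let $M,M'$ obey condition C1 with some $C_0>4$. Then $\Delta(M,M')\le n^{-c}$ for some $c>0$ in each of the following cases.*

(i) *The entries are arbitrary complex variables which match to order four.*

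(ii) *$M$ and $M'$ have the same type, and $\kappa(M)=\kappa(M')$.*

By Theorem 2(ii), the equality in (ii) is also necessary for i.i.d. matrices.

For statistics that do not see the position of a labelled eigenvalue, no condition on $K$ is needed.

**Theorem 5** (Bulk universality with finite variance). *Let $M$ be admissible of type $\beta$, and let $f:\mathbb R^k\to\mathbb R$ be continuous and compactly supported.*

(i) *For fixed $\lambda$ in the interior of the limiting spectrum,*
$$\mathbf E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}f\big(p\rho_y(\lambda)(\lambda_{i_1}-\lambda),\dots,p\rho_y(\lambda)(\lambda_{i_k}-\lambda)\big)$$
*converges to the integral of $f$ against the $k$-point function of the bulk limit of the GOE ($\beta=1$) or the GUE ($\beta=2$).*

(ii) *Uniformly in the bulk index $i$, the quantity $\mathbf Ef(n(\lambda_{i+1}-\lambda_i),\dots,n(\lambda_{i+k}-\lambda_i))$ differs by $o(1)$ from its value for Gaussian entries.*

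Part (i) removes the moment, support and aspect ratio restrictions from the sine kernel result [TV1, Corollary 11]. Like [TV1], we treat only the bulk, and we do not optimize the exponents $c$.

### 1.4. Earlier work

For covariance matrices with rapidly decaying entries, universality of energy-averaged correlation functions was proved in [ESYY, PY]. Wang [W] extended the Four Moment theorem to the edge. The largest eigenvalue is universal exactly when $s^4\mathbf P(|\zeta|>s)\to0$; see [DY], and [LeY] for Wigner matrices. The threshold in Theorem 2 is a different one.

For Wigner matrices, universality of single gaps and at fixed energy was established in [EY, BEYY]. Aggarwal [A] reduced the hypothesis for bulk universality to $2+\delta$ moments. Johansson [J] treated finite variance for complex entries with a Gaussian component of order one.

The closest results on labelled eigenvalues also concern Wigner matrices with light tails. The homogenization theorem of [BEYY] compares such an eigenvalue with a Gaussian one through a mesoscopic linear statistic. This led to central limit theorems at scale $\sqrt{\log n}/n$ [BM, LS]. Landon and Sosoe [LS] also computed the effect of the fourth moment on the mean, as predicted in [TV2]. Global linear statistics with infinite fourth moment were studied in [BGM]. We know of no earlier determination of the threshold for labelled bulk eigenvalues, or proof of bulk universality from the variance alone without a Gaussian component.

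Theorems 2 and 3 are proved without Dyson Brownian motion. We use the entry-by-entry replacement of [TV1], but compute the effect of each replacement. A bounded number of rows and columns can be made Gaussian at small cost, and rotating them gives a closed $2\times2$ linear system for the effect of one entry.

Several ingredients have antecedents. Cancellation of fourth order terms in a comparison was used at the edge in [LSc], and Bourgade and Huang [BH] recently derived bulk universality from loop equations. Smoothed eigenvalues appear in [LLM], gains from odd terms in [KY], and Bernoulli decompositions in [AGKW]. Lemma 11 is a Mermin–Wagner type argument. Theorem 5 uses [LaY, LSY] through a reduction to the Hermitian flow; such a reduction was made by other means in [Y].

Sections 2 and 3 contain the technical lemmas. Theorem 3 and Corollary 4 are proved in Section 4, Theorem 2 in Section 5, and Theorem 5 in Section 6.

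### 1.5. Notation

We take $n$ large. The constants $c,C$, and those implied by $O(\cdot)$, $\ll$ and $\asymp$, may depend on fixed parameters, including the rate of convergence in Definition 1 and the laws of i.i.d. entries. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O_A(n^{-A})$ for every $A$.

For a $p\times n$ matrix $Y$, put
$$H(Y):=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad J:=\begin{pmatrix}I_p&0\\0&-I_n\end{pmatrix},\qquad N:=p+n.$$
We identify the $N$ indices with the *lines* (rows and columns) of $Y$. For a Hermitian matrix $H$ we write $\mu_1\le\dots\le\mu_N$ for its eigenvalues, $R=(H-z)^{-1}$ for its resolvent, and $\operatorname{Im}R=(R-R^*)/(2\sqrt{-1})$. Thus $\mu_{n+i}=\sqrt{\lambda_i}$ when $H=H(M/\sqrt n)$.

We fix a compact interval $I$ inside $(\sqrt{\lambda_-},\sqrt{\lambda_+})$ which contains a fixed neighborhood of $\sqrt{\gamma_i}$ for every bulk index $i$. We use the rigidity theorem [BEKYY, Theorem 2.10] in the following form. If all moments of the entries are uniformly bounded, then for each fixed $\omega>0$, w.o.p.,
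$$|\lambda_i-\gamma_i|\le n^{-1+\omega}\quad\text{for all bulk indices } i.\tag{1}$$

## 2. A local law

Call $X$ *almost admissible* if its entries are independent and all but $O(1)$ of them are those of $M/\sqrt n$, for an admissible $M$. Nothing is assumed about the remaining *exceptional* entries. All estimates will be uniform in their laws.

Let $m_1$ and $m_2$ be $\frac1n\sum_aR_{aa}$, summed over the rows and over the columns respectively. Their limits $\mathsf m_1,\mathsf m_2$ solve
$$\mathsf m_1(z+\mathsf m_2)=-y,\qquad \mathsf m_2(z+\mathsf m_1)=-1.\tag{2}$$
Hence $\mathsf m_1=\mathsf m_2+(1-y)/z$, and $\mathsf m_2$ is a root of $m^2+(z+\frac{1-y}z)m+1$. For $\operatorname{Re}z\in I$ and $0\le\operatorname{Im}z\le10$, the two roots are nonreal and have product one. They therefore lie in opposite half-planes, at distance $\gg1$ from the real axis. It follows that $\operatorname{Im}\mathsf m_1,\operatorname{Im}\mathsf m_2\asymp1$, and that the solution of (2) is locally Lipschitz stable.

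**Proposition 6** (Local law). *Let $X$ be almost admissible. Let $V$ be an independent Hermitian matrix commuting with $J$, whose entries on and above the diagonal are independent centered Gaussians of variance $O(n^{-3/2})$. Put $H=H(X)+V$, and fix $\omega,\delta>0$. Then w.o.p., for all $z=E+\sqrt{-1}\eta$ with $E\in I$ and $n^{-1+\omega}\le\eta\le10$,*
$$\max_{a,b}|R_{ab}|\le C,\qquad |m_1-\mathsf m_1|+|m_2-\mathsf m_2|\le\delta.$$
*Moreover, w.o.p., $\mu_{n+i}=\sqrt{\gamma_i}+o(1)$ for all bulk indices $i$.*

We take $V=0$ until Section 6.

*Proof.* The Marchenko–Pastur law holds under Lindeberg's condition [BS, Theorem 3.10]. By the rank inequality and McDiarmid's inequality, applied to the rows of $X$, it holds w.o.p. with error $o(1)$, whatever the exceptional entries are. Also $\|V\|=O(n^{-1/4})$ w.o.p. This gives the last assertion, and the estimate for $m_1,m_2$ at $\eta=10$.

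Let $\mathcal G$ be the event $|m_1-\mathsf m_1|+|m_2-\mathsf m_2|\le c_0$, with $c_0$ small. We may assume $\delta<c_0/2$. It suffices to prove for each $z$ that, w.o.p., $\mathcal G$ implies both bounds. One then descends in $\eta$ along a net of mesh $n^{-10}$.

Let $T$ be a set of at most $2\log^2n$ lines, and let $R'$ be the resolvent of $H$ with these indices deleted. The difference $R-(R'\oplus0)$ has rank at most $|T|$ and norm at most $2/\eta$, so the deletion changes $m_1,m_2$ by $o(1)$. We may thus condition on the minor and assume that it satisfies $\mathcal G$ with $2c_0$. In particular $\|R'\|_F^2=\eta^{-1}\operatorname{tr}\operatorname{Im}R'\ll n/\eta$.

For $a\in T$, let $h_a$ be the $a$th column of $H$ restricted to $T^c$. These vectors are independent of each other and of $R'$, and
$$(R_{TT})^{-1}=H_{TT}-z-(h_a^*R'h_b)_{a,b\in T}.\tag{3}$$

*Step 1: w.o.p., $\mathcal G$ implies $\|R_{TT}\|\le C$.* Each nonexceptional $\zeta$ can be realized as
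$$\zeta=\xi+\varsigma\alpha,\qquad |\alpha|\le L,\quad \mathbf E|\alpha|^2\ge\tfrac14,\tag{4}$$
where $\varsigma$ is a uniform sign independent of $(\xi,\alpha)$ and $L$ is a large constant. To see this, take independent copies $\zeta_1,\zeta_2$. Set $(\xi,\alpha)=\frac12(\zeta_1+\zeta_2,\zeta_1-\zeta_2)$ if $|\zeta_1|,|\zeta_2|\le L$, and $(\xi,\alpha)=(\zeta_1,0)$ otherwise.

Write $h_a=f_a+g_a$, where $g_a$ carries the terms $\varsigma\alpha/\sqrt n$ and $f_a$ carries everything else. Let $B=\operatorname{Im}R'$. Let $\Pi$ be the orthogonal projection whose kernel is spanned by the vectors $B^{1/2}f_a$, and put $B'=B^{1/2}\Pi B^{1/2}$. Then $0\preceq B'\preceq B$ and $\operatorname{tr}(B-B')\le|T|/\eta$. As matrices indexed by $T$,
$$(h_a^*Bh_b)\succeq(h_a^*B'h_b)=(g_a^*B'g_b).$$
The matrix $B'$ does not depend on the signs in the $g_a$. The Hanson–Wright inequality in these signs gives, w.o.p.,
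$$g_a^*B'g_b=\delta_{ab}\,\frac1n\sum_l|\alpha_{al}|^2B_{ll}+O(n^{-\omega/3}).$$
By Hoeffding's inequality in the $\alpha_{al}$, the normalized sum is w.o.p. at least $\frac14\min(\operatorname{Im}m_1,\operatorname{Im}m_2)-o(1)$. So the imaginary part of (3) is $\preceq-c$, and $\|R_{TT}\|\le C$.

Taking $|T|\le2$ bounds all entries of $R$. The same argument bounds the entries of $R'$.

*Step 2: the equations (2).* Partition the rows into sets $T$ of size between $\log^2n$ and $2\log^2n$. Fix one of them. By Step 1, we may assume that $|R'_{ll}|\le C$ for all $l$.

If row $a$ has no exceptional entry, then $h_a^*R'h_a=m_2+o(1)$ in probability. Indeed, the diagonal part obeys the law of large numbers by uniform integrability, and the off-diagonal part has second moment $O(\|R'\|_F^2/n^2)=O(n^{-\omega})$.

Reveal the vectors $h_a$ in order. Call $a$ *bad* if it has an exceptional entry, or if one of the following holds:

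- $h_a^*R'h_a$ differs by more than $\delta$ from the value of $m_2$ for the minor;
- $\|R'h_a\|+\|R'^*h_a\|>n^{1/2-\omega/4}$;
- $|h_a^*R'h_b|+|h_b^*R'h_a|>n^{-\omega/8}$ for some earlier $b$ that is not bad.

By second moment bounds, each nonexceptional row is bad with conditional probability $o(1)$. Hence, w.o.p., at most $\delta|T|$ rows are bad.

Since $\|H_{TT}\|=o(1)$ w.o.p., (3) now reads $(R_{TT})^{-1}=-(z+m_2+A)$. Here $A$ is the sum of a matrix of norm $O(\delta)$ and a matrix of rank at most $2\delta|T|$. Therefore
$$R_{TT}+(z+m_2)^{-1}=-(z+m_2)^{-1}AR_{TT}$$
has a decomposition of the same kind. Its norm is $O(1)$ by Step 1, so its trace is $O(\delta|T|)$.

Summing over $T$ gives $m_1=-y/(z+m_2)+O(\delta)$. In the same way $m_2=-1/(z+m_1)+O(\delta)$. Since $\delta$ is arbitrary, the stability of (2) finishes the proof. ∎

In particular, w.o.p., each subinterval of $I$ of length $\ell\ge n^{-1+\omega}$ contains $O(n\ell)$ eigenvalues.

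## 3. The main technical lemmas

### 3.1. Smoothed singular values

We use two smoothing scales.

- *Fine scale:* $\eta=n^{-1-\tau}$, with $\tau>0$ small. Here $A\lesssim B$ means $|A|\ll n^{C\tau}B$, with $C$ independent of $\tau$.
- *Coarse scale:* $\eta=n^{-9/10}$. Here $A\lesssim B$ means $|A|\ll B$.

For Hermitian $H$, define $\tilde s_i$ by $\mathcal N(\tilde s_i)=n+i-\frac12$, where
$$\mathcal N(E):=\sum_\mu\Big(\frac12+\frac1\pi\arctan\frac{E-\mu}\eta\Big).$$
This is a smooth function of $H$, invariant under unitary conjugation. Put
$$R_i:=R(\tilde s_i+\sqrt{-1}\eta),\qquad P_i:=\frac{n\operatorname{Im}R_i}{\operatorname{tr}\operatorname{Im}R_i}.$$
Implicit differentiation in a direction $\dot H$, and the identity $RH=1+zR$, give
$$\partial_{\dot H}(n\tilde s_i)=\operatorname{tr}(\dot HP_i),\qquad P_i(H-\tilde s_i)=\eta\,\frac{n\operatorname{Re}R_i}{\operatorname{tr}\operatorname{Im}R_i}.\tag{5}$$

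Call a function of the matrix *tame* if it and its partial derivatives in the entries have two properties. They are $\lesssim1$ w.o.p. at each matrix covered by Proposition 6, and they are $O(n^C)$ everywhere. Only derivatives of bounded order will occur. Their expectations are then $\lesssim1$.

**Lemma 7** (Smoothing). *Let $i$ be a bulk index. The entries of $P_i$ and $R_i$, the quantity $n/\operatorname{tr}\operatorname{Im}R_i$, and the first derivatives of $n\tilde s_i$ are tame. Moreover, w.o.p., $|\tilde s_i-\mu_{n+i}|$ is at most $n^{-1-\tau/2}$ at the fine scale, and is $O(\eta\log n)$ at the coarse scale.*

*Proof.* At the fine scale let $h=n^{-1-\tau/2}$. The bound on eigenvalue counts, with $\omega=\tau/4$, gives
$$\sum_\mu\frac{\eta}{h+|\mu-\mu_{n+i}|}\ll\frac{\eta n^{\tau/4}}h+n\eta\log n=o(1).$$
Hence $\mathcal N(\mu_{n+i}+h)\ge n+i-o(1)$ and $\mathcal N(\mu_{n+i}-h)\le n+i-1+o(1)$. At the coarse scale, $\mathcal N(\mu_{n+i})=n+i+O(n\eta\log n)$, and $\mathcal N'\gg n$ on $I$. This proves the last assertion.

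As functions of $\eta$, both $\eta\operatorname{Im}R_{aa}$ and $\eta/\operatorname{Im}R_{aa}$ are increasing. Also $|\partial_\eta R_{ab}|\le\eta^{-1}\max_l\operatorname{Im}R_{ll}$. Proposition 6 thus yields, w.o.p. and at either scale,
$$(R_i)_{ab}\lesssim1,\qquad n/\operatorname{tr}\operatorname{Im}R_i\lesssim1.$$
For $\nu\ge2$ we have $|(R^\nu)_{ab}|\le\eta^{1-\nu}\max_l\operatorname{Im}R_{ll}$, so the entries of $n^{1-\nu}R_i^\nu$ are $\lesssim1$ too. By (5), every derivative in question is a polynomial in these entries, the traces $n^{-\nu}\operatorname{tr}R_i^\nu$, their conjugates, and $n/\operatorname{tr}\operatorname{Im}R_i$.

Finally, $\mathcal N(\tilde s_i)$ is a half-integer, so some eigenvalue lies within $N\eta$ of $\tilde s_i$. This gives $\operatorname{tr}\operatorname{Im}R_i\ge n^{-C}$ for every $H$, and hence the deterministic bounds. ∎

### 3.2. Replacing a line

From now on, a Gaussian entry means one of the given type with the given variance. Put $\theta:=\sqrt{K/n}$. A normalized entry $x=\zeta/\sqrt n$ satisfies
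$$\mathbf E|x|^2\min(|x|^2,1)\ll\theta^2/n,\qquad \mathbf E|x|^2\min(|x|,1)\ll\theta/n,$$
the second by Cauchy–Schwarz. So do the normalized entries of $M^0$ and of a Gaussian matrix.

Let $x,x'$ be two such variables of the same type, and write $\|\phi\|_\nu=\sup|\nabla^\nu\phi|$. Expanding $\phi$ at $0$, to second order only when $|x|>1$, gives
$$|\mathbf E\phi(x)-\mathbf E\phi(x')|\ll(\|\phi\|_2+\|\phi\|_3)\,\theta/n,\tag{6}$$
$$|\mathbf E\phi(x)-\mathbf E\phi(x')|\ll|\nabla^3\phi(0)|\,\theta/n+(\|\phi\|_2+\|\phi\|_4)\,\theta^2/n.\tag{7}$$

Say that a function is *even* in a line if negating that line leaves it unchanged, and *odd* if this changes its sign.

**Lemma 8** (Replacement of a line). *Let $X$ be almost admissible of type $\beta$. Let $\Phi$ be tame, and even in all but $O(1)$ lines.*

(i) *Replacing the nonexceptional entries of one line by independent Gaussians changes $\mathbf E\Phi(X)$ by $\lesssim\theta^2$.*

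(ii) *Suppose that $\Phi$ is odd in a row and in a column, that their common entry is $0$, and that they contain no other exceptional entry. Then $\mathbf E\Phi(X)\lesssim\theta^3$.*

*Proof.* Replace the entries one at a time. At each step let $\phi(x)$ be the expectation of $\Phi$ with the current entry set equal to $x$. This creates one more exceptional entry, so $\|\phi\|_\nu\lesssim1$. By (6), replacing a line costs $\lesssim\theta$.

To improve this, consider the entry where our line meets a line $l$. For all but $O(1)$ choices of $l$, the function $\Phi$ is even in $l$, and $l$ has no other exceptional entry. The third derivatives of $\Phi$ in the current entry are then odd in $l$. When that entry is $0$ and the rest of $l$ is Gaussian, their expectations vanish. By the bound just proved, $\nabla^3\phi(0)\lesssim\theta$. Summing (7), and using (6) for the remaining $l$, gives (i).

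For (ii), note that the expectation vanishes once the row is Gaussian. Replace its entries using (6). Each derivative of $\phi$ is the expectation of a function that is still odd in the column, and so is $\lesssim\theta^2$ by (i). The total cost is $\lesssim\theta^3$. ∎

## 4. Proof of Theorem 3 and Corollary 4

For $\sqrt\gamma\in I$, the denominator in the definition of $\psi_\gamma$ is $\asymp1+v^2$. Thus $\psi_\gamma(t)=O(\min(t,1))$, and
$$\psi_\gamma(t)-\frac{\gamma t}y=-\frac\gamma y\int_0^t\frac{v(v+1+y-\gamma)}{v^2+(1+y-\gamma)v+y}\,dv=O(t\min(t,1)).\tag{8}$$
The same bounds hold for derivatives in $\gamma$. Consequently
$$|\mathbf ES(\gamma)|\ll K,\qquad\operatorname{Var}S(\gamma)\ll K,\qquad\mathbf E\|S\|_{C^1}\ll K.\tag{9}$$
The last bound follows from the first two, applied to $S,S',S''$, by the Sobolev inequality. These bounds also hold for partial sums of $S$.

Define vectors $u(Y),\psi(x)\in\mathbb R^k$ by
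$$u_j(Y):=2n\sqrt{\gamma_{i_j}}\big(\tilde s_{i_j}(H(Y))-\sqrt{\gamma_{i_j}}\big),\qquad\psi_j(x):=\psi_{\gamma_{i_j}}(|x|^2).$$
In the next two results we work at either scale, assuming $\eta\le K/n$. The function $G$ is smooth, is supported in a ball of radius $\ell\ge K$ about the origin, and has derivatives of orders $1,\dots,20$ bounded by $A$. We put $\mathcal E:=A\ell/n$.

### 4.1. The effect of one entry

Fix a row $q$ and a column $r$. Let $D$ be the matrix with a single entry $1$, in position $(q,r)$.

**Lemma 9** (One entry). *Let $\sqrt nZ^\circ$ be admissible of type $\beta$, with $K(\sqrt nZ^\circ)\ll K$, and with row $q$ and column $r$ Gaussian. For $x\in\mathbb R$ and $w=O(1)$, put*
$$e(x,w):=\mathbf EG\big(u(Z^\circ+xD)-\psi(x)+w\big).$$
*Then $\partial_xe\lesssim\mathcal E$. For $|x|\le1$, the same bound holds for the derivatives of $\partial_xe$ in $(x,w)$ of order at most four.*

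*Proof.* Fix $j$, and abbreviate
$$H=H(Z^\circ+xD),\quad\gamma=\gamma_{i_j},\quad P=P_{i_j},\quad\Theta=\partial_jG(u-\psi(x)+w),\quad Q=\mathbf E\,\Theta P.$$
By (5), $\partial_xe$ is the sum over $j$ of
$$4\sqrt\gamma\operatorname{Re}Q_{qr}-\psi_j'(x)\,\mathbf E\Theta.\tag{10}$$

On the support of $\Theta$ we have $\tilde s_{i_j}-\sqrt\gamma=O(\ell/n)$. So (5) shows that
$$\text{the entries of }\mathcal E^{-1}\,\Theta P(H-\sqrt\gamma)\text{ are tame.}\tag{11}$$
Since $J$ anticommutes with $H$ and $P$ commutes with $H$, we have $\operatorname{tr}(JPH)=0$. By (11), $\frac1n\operatorname{tr}(JQ)\lesssim\mathcal E$. As $\operatorname{tr}P=n$, the average $\frac1n\sum_lQ_{ll}$ over the rows differs from $\frac12\mathbf E\Theta$ by $\lesssim\mathcal E$.

Let $\{a,a'\}=\{q,r\}$, and let $l\ne a$ be a line parallel to $a$. Suppose for the moment that line $l$ is Gaussian as well. Consider
$$U=\exp(t\mathsf A),\qquad\mathsf A=\omega e_le_a^*-\bar\omega e_ae_l^*,$$
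where $\omega=1$ if $\beta=1$, and $\omega$ is any unit complex number if $\beta=2$. Conjugation by $U$ preserves the law of $H(Z^\circ)$, fixes $\Theta$, and conjugates $P$. To first order, it adds $tx(\omega e_le_{a'}^*+\bar\omega e_{a'}e_l^*)$ to $H(xD)$.

Differentiate at $t=0$. The $(q,l)$ entry of $[\mathsf A,Q]$ is $\bar\omega(Q_{qa}-\delta_{qa}Q_{ll})$, so
$$x\,\mathbf E\frac{\partial(\Theta P_{ql})}{\partial H_{a'l}}=Q_{qa}-\delta_{qa}Q_{ll}.\tag{12}$$
For $\beta=2$ this is a Wirtinger derivative, and we have compared the coefficients of $\bar\omega$. For $\beta=1$ it is the derivative in the underlying entry of the rectangular matrix.

The functions in (12) are even in every line other than $q,r,l$. By Lemma 8(i), (12) therefore holds without the assumption on line $l$, up to an error $\lesssim(1+|x|)\mathcal E$.

Now sum over $l$ and divide by $n$. Including the term $l=a$ costs $\lesssim(1+|x|)A/n$. Line $a'$ is Gaussian, so integration by parts turns the left side into
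$$x\,\mathbf E\,\Theta\sum_lP_{ql}H(Z^\circ)_{la'}=x\,\mathbf E\,\Theta\big((PH)_{qa'}-xP_{qa}\big).$$
Apply (11), first with $a=q$ and then with $a=r$. Up to errors $\lesssim(1+|x|)\mathcal E$, we obtain
$$\begin{aligned}(y+x^2)Q_{qq}-x\sqrt\gamma\,Q_{qr}&=\tfrac12\mathbf E\Theta,\\ (1+x^2)Q_{qr}-x\sqrt\gamma\,Q_{qq}&=0.\end{aligned}$$
The determinant is $x^4+(1+y-\gamma)x^2+y$. It is $\asymp1+x^4$ because $\gamma$ is in the bulk. Hence, up to an error $\lesssim\mathcal E$,
$$4\sqrt\gamma\,Q_{qr}=\frac{2\gamma x\,\mathbf E\Theta}{x^4+(1+y-\gamma)x^2+y}=\psi_j'(x)\,\mathbf E\Theta.$$
So (10) is $\lesssim\mathcal E$.

Each error above is a smooth function of $x$ times one of two things: the expectation of $\mathcal E$ times a tame function, or the change in the expectation of $A$ times a tame function when a line is replaced. Differentiating in $x$ or $w$ produces terms of the same two kinds, still even in all lines other than $q,r,l$. This proves the last assertion. ∎

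### 4.2. Replacing all entries

**Proposition 10** (Comparison with a shift). *Let $M$ be admissible of type $\beta$. Put $X=M/\sqrt n$ and $X^0=M^0/\sqrt n$, taken independent. Then*
$$\mathbf EG(u(X))-\mathbf EG(u(X^0)+\mathbf S)\lesssim AK\ell/n.$$

*Proof.* Replace the entries of $X$ by those of $X^0$ one at a time. Whenever an entry $x$ is replaced by $x^0$, add $\psi(x)-\psi(x^0)$ to the argument of $G$. Note that $\psi(x^0)$ is deterministic.

The accumulated shift $w$ depends only on entries that have already been removed, so it is independent of the current matrix. Also $\mathbf E|w|\ll K$ by (9). Condition on $w$ and absorb it into $G$. This replaces $\ell$ by $\ell+|w|$.

Let $(q,r)$ be the current position, and let $Z$ be the current matrix with this entry set to $0$. The error at this step is $\mathbf Eb(x)$, where for deterministic $x$
$$b(x):=\mathbf EG(u(Z+xD))-\mathbf EG\big(u(Z+x^0D)+\psi(x)-\psi(x^0)\big).$$
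Since $\mathbf Eb(x^0)=0$, it suffices to bound $\mathbf Eb(x)-\mathbf Eb(x^0)$.

Let $Z^\circ$ be $Z$ with all of row $q$ and column $r$ made Gaussian. Split $b=b_1+b_2+b_3$, where
$$\begin{aligned}b_1(x)&=\mathbf EG(u(Z+xD))-\mathbf EG(u(Z^\circ+xD)),\\ b_2(x)&=\mathbf EG(u(Z^\circ+xD))-\mathbf EG(u(Z^\circ)+\psi(x)),\\ b_3(x)&=\mathbf EG(u(Z^\circ)+\psi(x))-\mathbf EG\big(u(Z+x^0D)+\psi(x)-\psi(x^0)\big).\end{aligned}$$

Adding an independent centered variable of variance $1/n$ to one entry changes the expectation of a tame function by $\lesssim1/n$. Also $\psi(x^0)=O(1/n)$, and $\psi$ has bounded derivatives. Lemma 8(i) therefore gives $\|b_1\|_\nu,\|b_3\|_\nu\lesssim\mathcal E$ for $\nu=2,4$.

The function $b_3$ and the second term of $b_1$ are even in $x$. Lemma 8(ii) applies to the third derivatives at $0$ of the first term of $b_1$. So $\nabla^3(b_1+b_3)(0)\lesssim A\theta^3$. By (7), $b_1+b_3$ contributes $\lesssim(A\theta^4+\mathcal E\theta^2)/n$.

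Multiplying the Gaussian row $q$ by a phase shows that $b_2$ depends only on $|x|$. For real $x$,
$$b_2(x)=\int_0^x(\partial_xe)(x',\psi(x))\,dx'.$$
By Lemma 9 and evenness, there is a number $c_2\lesssim\mathcal E$ such that
$$b_2(x)-c_2|x|^2\lesssim\mathcal E|x|^2\min(|x|^2,1)\quad\text{for all }x.$$
The variances of $x$ and $x^0$ agree, so $b_2$ contributes $\lesssim\mathcal E\theta^2/n$.

Averaging over $w$ and summing over the $pn$ steps proves the claim. ∎

### 4.3. Conclusion

*Proof of Theorem 3.* Work at the fine scale, with $\tau$ small in terms of $\delta$, and put $\ell=Kn^{\delta/2}$. The error in Proposition 10 is then $\lesssim An^{-\delta}$.

By (1), (9) and Lemma 7, $|u(X^0)+\mathbf S|\le\ell/4$ with probability $1-O(n^{-\delta/2})$. Applying Proposition 10 to a smooth cutoff shows that $|u(X)|\le\ell/2$ with probability $1-n^{-c}$. On these events, for both ensembles, we have w.o.p.
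$$n(\lambda_{i_j}-\gamma_{i_j})=u_j+O(n^{-\tau/2}+\ell^2/n),$$
and $\ell^2/n\le n^{-\delta}$.

Given a bounded Lipschitz test function, translate it by $(n\gamma_{i_j})_j$, mollify it at scale $n^{-\tau}$, and cut it off smoothly between radii $\ell/2$ and $\ell$. Proposition 10 applies with $A\ll n^{C\tau}$, and the theorem follows. ∎

*Proof of Corollary 4.* For (i), mollify $G$ at scale $n^{-\tau}$. Replace $\lambda_i$ by $\chi(\tilde s_i)$, where $\chi$ is smooth, compactly supported, and equal to $s^2$ on $[0,3]$. By Lemma 7 this costs $O(n^{-\tau/2})$, and the derivatives of the resulting function are $\lesssim1$ in expectation. Expanding to fourth order, the exchange of one entry costs
$$\lesssim\mathbf E\min(|x|^4,|x|^5)+\mathbf E\min(|x'|^4,|x'|^5)\ll n^{-2-\min(C_0-4,1)/2}.$$
Sum over the entries and take $\tau$ small.

For (ii), use
$$\psi_\gamma(t)=\frac{\gamma t}y+\frac{\gamma(\gamma-1-y)}{2y^2}t^2+O(\min(t^2,t^3)).\tag{13}$$
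With the von Bahr–Esseen inequality for $\sum|\zeta_{qr}|^4$, this gives
$$S(\gamma)=\frac\gamma y\cdot\frac1n\sum_{q,r}(|\zeta_{qr}|^2-1)+\frac{\gamma(\gamma-1-y)}{2y}\,\kappa(M)$$
up to $O(n^{-c})$ in $L^1$. By Lyapunov's central limit theorem, the normalized sum is within $n^{-c}$, in the metric $d$, of a centered Gaussian of variance $y\kappa(M)$. Now apply Theorem 3. ∎

## 5. Proof of Theorem 2

### 5.1. The upper bound

**Lemma 11** (Insensitivity to smooth shifts). *Let $f$ be a $C^1$ function on $\{s^2:s\in I\}$, and put $v=(f(\gamma_{i_j}))_j$. Then*
$$d(\Lambda(M^0)+v,\Lambda(M^0))\ll\frac{\|f\|_{C^1}}{\sqrt{\log n}}+n^{-c}.$$

*Proof.* Let $t=n^{-1/8}$, and let $M^t=\sqrt{1-t}\,M^0+\sqrt t\,M^{\rm G}$ with $M^{\rm G}$ Gaussian and independent. For this ensemble $\mathbf E|S(\gamma)|\ll\sqrt t$. By Theorem 3 we may therefore replace $M^0$ by $M^t$.

Integrating over translates of the test function, it suffices to prove
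$$|\mathbf E\,v\cdot\nabla G(\Lambda(M^t))|\ll1/\sqrt{\log n}\tag{14}$$
when $\|f\|_{C^1}\le1$ and $G$ is smooth with $|G|,|\nabla G|\le1$.

Choose a smooth $\phi_0$ with values in $[0,1]$, equal to $1$ for $|s|\le n^{-1/2}$, vanishing for $|s|\ge n^{-1/4}$, and satisfying $|\phi_0'(s)|\ll1/(|s|\log n)$. Define an odd function $\phi$ by
$$\phi(s)=\frac{f(s^2)}{2s}\Big(1-\prod_j\big(1-\phi_0(s-\sqrt{\gamma_{i_j}})\big)\Big)\qquad(s>0).$$
Let $\mathcal V$ be the vector field on $p\times n$ matrices given by $H(\mathcal V(X))=\frac1n\phi(H(X))$. It moves each singular value $s$ with velocity $\phi(s)/n$. By (1), at $X=M^t/\sqrt n$ it moves $\Lambda$ with velocity $v+O(n^{-1/2})$ w.o.p.

Condition on $M^0$. For a Gaussian vector $g$ of covariance $\sigma^2I$, integration by parts gives $\mathbf E\,\partial_{\mathcal V}F=\mathbf EF\Xi$, where $\Xi=\sigma^{-2}g\cdot\mathcal V-\operatorname{div}\mathcal V$. A second integration by parts gives
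$$\mathbf E\,\Xi^2\le\sigma^{-2}\mathbf E|\mathcal V|^2+\mathbf E\|\nabla\mathcal V\|_F^2.$$
In our case $\sigma^2=t/(\beta n)$. In an eigenbasis, the derivative of $H\mapsto\phi(H)$ multiplies entries by the divided differences $\phi[\mu,\mu']$. So
$$\mathbf E\,\Xi^2\ll\frac1{nt}\mathbf E\sum_\mu\phi(\mu)^2+\frac1{n^2}\mathbf E\sum_{\mu,\mu'}\phi[\mu,\mu']^2.$$
The first term is $O(n^{-1/8})$, by the bound on eigenvalue counts.

In the second term, the factor $f(s^2)/2s$ contributes $O(n^{-1/4})$, so it is enough to treat one translate of $\phi_0$. Group the eigenvalues by their distance $\approx2^an^{-1/2}$ from its center, with $a=0$ covering the plateau. For groups $a\le b\ll\log n$ there are $O(n2^{a+b})$ pairs, and each has divided difference
$$O\Big(\frac{(1+b-a)\sqrt n}{2^b\log n}\Big).$$
Eigenvalues at distance $\gg1$ contribute $O(n^{-1/4})$. The second term is therefore
$$\ll\frac1{\log^2n}\sum_{a\le b\ll\log n}2^{a-b}(1+b-a)^2+n^{-1/4}\ll\frac1{\log n}.$$
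Cauchy–Schwarz now gives (14). ∎

*Proof of Theorem 2(i).* We may assume $K(M),K(M')\le\sqrt{\log n}$. Apply Theorem 3, and then Lemma 11 conditionally on $S$. By (9), $\Delta(M,M^0)\ll K(M)/\sqrt{\log n}$. The same holds for $M'$. ∎

### 5.2. The lower bound

**Lemma 12** (Size of the fluctuations). *There are an index $i\in[\varepsilon p,p/2]$ and a number $c_n$ such that $|n\lambda_i(M^0)-c_n|\ll\sqrt{\log n}$ with probability at least $\frac12$.*

*Proof.* By Theorem 3 and (9), it suffices to prove this for a Gaussian matrix, with probability $\frac34$. The ordered singular values $s_a=\sqrt{\lambda_a}$ have density proportional to
$$\prod_{a<b}(s_b^2-s_a^2)^\beta\prod_as_a^{\beta(n-p+1)-1}e^{-\beta ns_a^2/2}.$$
This density is log-concave. The Hessian of its negative logarithm dominates the form
$$\mathcal Q(v)=n|v|^2+\sum_{a<b}\frac{(v_a-v_b)^2}{(s_a-s_b)^2}.$$
By the Brascamp–Lieb inequality [BL], $\operatorname{Var}s_i\le\mathbf E\sup_vv_i^2/\mathcal Q(v)$.

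Let $\bar v_m$ be the average of $v_i,\dots,v_{i+2^m-1}$, for $1\le2^m\le p/2$. The difference $\bar v_{m-1}-\bar v_m$ is half the average of $v_a-v_b$, with $a$ in the first half of this block and $b$ in the second. These sets of pairs are disjoint for different $m$. The last average has square $O(|v|^2/n)$. Cauchy–Schwarz gives
$$\operatorname{Var}s_i\ll n^{-2}+\sum_m4^{-m}\,\mathbf E(s_{i+2^m-1}-s_i)^2.$$

Each $s_{i+h}-s_i$ is nonnegative and log-concave, so its second moment is $O((\mathbf E(s_{i+h}-s_i))^2)$. The numbers $\mathbf E(s_{a+1}-s_a)$ have sum $O(1)$. By the Hardy–Littlewood maximal inequality, some $i\in[\varepsilon p,p/2]$ satisfies $\mathbf E(s_{i+h}-s_i)\ll h/n$ for all $h$. For this index $\operatorname{Var}s_i\ll n^{-2}\log n$, and the claim follows from Chebyshev's inequality. ∎

*Proof of Theorem 2(ii).* The upper bound follows from (i). For the lower bound we may take $k=1$. Take $i$ and $c_n$ from Lemma 12, and write $\gamma=\gamma_i$ and $Z=n\lambda_i(M^0)$. Let $S,S'$ be the shifts at $\gamma$ for $M,M'$.

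The density $\rho_y$ is a semicircle density centered at $1+y$, multiplied by a strictly decreasing function. Its median is therefore below $1+y$, and $1+y-\gamma\gg1$. Put
$$G(v)=\tanh\frac{v-c_n}{\sqrt{\log n}}.$$

*Case 1: $\mathbf E|\zeta|^4<\infty$.* By (13) and dominated convergence,
$$\mathbf ES-\mathbf ES'=\frac{\gamma(\gamma-1-y)}{2y}\big(\mathbf E|\zeta|^4-\mathbf E|\zeta'|^4\big)+o(1),$$
which is bounded away from zero. By (9) and Taylor's formula,
$$\mathbf EG(Z+S)-\mathbf EG(Z+S')=(\mathbf ES-\mathbf ES')\,\mathbf EG'(Z)+O(1/\log n).$$
Lemma 12 gives $\mathbf EG'(Z)\gg1/\sqrt{\log n}$, and Theorem 3 finishes this case.

In the remaining cases $K=K(M)\to\infty$. Since $1+y-\gamma\gg1$, the expression (8) is at most $-ct\min(t,1)$. Thus $\mathbf ES\le-2c_1K$ for some $c_1>0$.

*Case 2: $K\to\infty$ and $K\le n^{1/4}$.* We have $\mathbf E(S+c_1K)_+\ll\operatorname{Var}S/K\ll1$ and $\mathbf E|S'|\ll1$. Since $G$ is increasing,
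$$\mathbf EG(Z+S')-\mathbf EG(Z+S)\ge\mathbf E\big[G(Z)-G(Z-c_1K)\big]-O(1/\sqrt{\log n}).$$
By Lemma 12 the right side is $\gg\min(1,K/\sqrt{\log n})$. Apply Theorem 3 again.

*Case 3: $K>n^{1/4}$.* Use Proposition 10 at the coarse scale, with the test function $g((v-\mathbf ES)/K)$. Here $g$ is a smooth function with values in $[0,1]$, supported in $[-c_1,c_1]$, with $g(0)=1$. Then $A\ll1/K$ and $\ell\ll K$, so the error is $O(K/n)=o(1)$.

By (1), (9) and Lemma 7, $u(X^0)+S=\mathbf ES+o(K)$ in probability. Hence $u(X)\le-c_1K$ with probability $1-o(1)$, and so $n(\lambda_i(M)-\gamma)\le-cK$ with probability $1-o(1)$. On the other hand, Theorem 3 and (1) give $n|\lambda_i(M')-\gamma|\le n^{1/8}$ with probability $1-o(1)$. Thus $\Delta(M,M')\gg1$. ∎

## 6. Proof of Theorem 5

We use the following special case of [LSY, Theorem 2.2] and [LaY, Theorem 2.5 and Lemma 3.2]. Both papers present the real case and record that the complex case is the same.

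**Theorem 13** (Landon–Sosoe–Yau; Landon–Yau). *Let $H_0$ be a deterministic $N\times N$ real symmetric or Hermitian matrix with $\|H_0\|\le N^C$. Suppose that*
$$\operatorname{Im}\tfrac1N\operatorname{tr}(H_0-z)^{-1}\asymp1\quad\text{for }|\operatorname{Re}z-E|\le N^{-1/10},\ \ N^{-9/10}\le\operatorname{Im}z\le10.$$
*Add to $H_0$ a GOE or GUE matrix with off-diagonal variance $T/N$, where $T\asymp N^{-3/4}$. Let $\rho_{\rm fc}$ be the density of the free convolution of the spectral measure of $H_0$ with the semicircle law of variance $T$. Then $\rho_{\rm fc}\asymp1$ within $\frac12N^{-1/10}$ of $E$. Against smooth compactly supported test functions, the following agree up to $o(1)$ with their GOE or GUE counterparts:*

- *the correlation functions at $E$, rescaled by $N\rho_{\rm fc}(E)$;*
- *the gaps following the eigenvalue with a given label, rescaled by the value of $N\rho_{\rm fc}$ at the corresponding quantile, provided that this quantile is within $\frac12N^{-1/10}$ of $E$.*

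By approximation we may take $f$ smooth, and by the substitution $\lambda=s^2$ we may work with singular values. At the fine scale, let $F$ be either
$$\sum_{i_1,\dots,i_k\ \mathrm{distinct}}f\big(n(\tilde s_{i_1}-E),\dots,n(\tilde s_{i_k}-E)\big)\quad\text{or}\quad f\big(n(\tilde s_{i+1}-\tilde s_i),\dots,n(\tilde s_{i+k}-\tilde s_i)\big).$$
In the sum, $E=\sqrt\lambda$ and the indices run over the bulk, with $\varepsilon$ small in terms of $\lambda$. For any fixed $\omega>0$, w.o.p. at most $n^\omega$ labels contribute. By Lemma 7, $F$ is tame, and it differs w.o.p. by $o(1)$ from the unsmoothed statistic. Put $t=n^{-3/4}$.

*Step 1: adding a Gaussian component.* Use (4), viewing each entry as a vector in $\mathbb R^\beta$. For large $L$, the matrix $\Sigma=\mathbf E\alpha\alpha^T$ is close to $I/(2\beta)$. For $0\le\vartheta\le t$ set
$$\zeta_\vartheta=\xi+\varsigma A_\vartheta\alpha+\sqrt\vartheta\,g,\qquad A_\vartheta=(I-\vartheta\Sigma^{-1}/\beta)^{1/2},$$
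with $g$ an independent standard Gaussian of type $\beta$. These variables have the covariance of $\zeta$, and they form an admissible ensemble.

Expand a smooth $\phi$ around $\xi/\sqrt n$ and use the symmetry of $\varsigma$. This gives
$$\frac d{d\vartheta}\mathbf E\phi\Big(\frac{\zeta_\vartheta}{\sqrt n}\Big)=\frac1{2n}\mathbf E\Big\langle\nabla^2\phi\Big(\frac\xi{\sqrt n}\Big),\frac d{d\vartheta}(A_\vartheta\alpha\alpha^TA_\vartheta)+\frac I\beta\Big\rangle+O(n^{-3/2}\|\phi\|_3).$$
Since $\mathbf E|\xi|\ll1$, we may replace $\nabla^2\phi(\xi/\sqrt n)$ by $\nabla^2\phi(0)$ with an error of the same size. The main term then vanishes. So replacing every $\zeta$ by $\zeta_t$ changes $\mathbf EF$ by $\lesssim tn^{1/2}=n^{-1/4}$.

The new matrix is $X_0+\sqrt{t/n}\,M^{\rm G}$, where $X_0$ is $\sqrt{(1-t)/n}$ times an admissible matrix.

*Step 2: filling the diagonal blocks.* Let $\Gamma$ be an $N\times N$ GOE or GUE matrix with off-diagonal variance $1/n$. Split it into its off-diagonal blocks $\Gamma_{\rm o}$ and its diagonal blocks $\Gamma_{\rm d}$. For $0\le\vartheta\le1$ put
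$$H_\vartheta=H(X_0)+\sqrt{t(1-\vartheta/2)}\,\Gamma_{\rm o}+\sqrt{t\vartheta/2}\,\Gamma_{\rm d}.$$
At $\vartheta=0$ this is the matrix from Step 1, and $H_1=H(X_0)+\sqrt{t/2}\,\Gamma$. Up to a scalar factor $1+o(1)$, each $H_\vartheta$ is covered by Proposition 6. Since $J\Gamma J=\Gamma_{\rm d}-\Gamma_{\rm o}$, Gaussian interpolation gives
$$\frac d{d\vartheta}\mathbf EF(H_\vartheta)=\frac t4\,\mathbf EF''(H_\vartheta)[\tilde\Gamma,J\tilde\Gamma J],$$
where $\tilde\Gamma$ is an independent copy of $\Gamma$.

Differentiate (5). We find that $F''[\Gamma_1,\Gamma_2]$ is w.o.p. a combination, with total weight $\lesssim1$, of terms
$$\operatorname{tr}(A\Gamma_1)\operatorname{tr}(B\Gamma_2)\qquad\text{and}\qquad\operatorname{Im}\operatorname{tr}(R_i\Gamma_1R_i\Gamma_2).$$
Here $A,B$ are among the matrices $R_i$, $R_i^2/n$ and their adjoints. Averaging over $\tilde\Gamma$ leaves terms $\frac1n\operatorname{tr}(AJBJ)$ and $\frac1n\operatorname{Im}\big[(\operatorname{tr}JR_i)^2\big]$.

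W.o.p. we have $\|JH_\vartheta+H_\vartheta J\|\ll\sqrt t$. In an eigenbasis of $H_\vartheta$, this gives $|J_{\mu\mu'}|\ll\sqrt t$ whenever $\mu,\mu'\ge c$, where $c=\frac12\min I$. The eigenvalues $A_\mu$ of $A$ satisfy $\sum_\mu|A_\mu|\lesssim n$, and $A_\mu\lesssim1$ for $\mu<c$. The same holds for $B$. Using $\sum_{\mu'}|J_{\mu\mu'}|^2=1$, we get
$$\operatorname{tr}(AJBJ)\lesssim tn^2+n,\qquad\operatorname{tr}JR_i\lesssim n,\qquad\operatorname{Im}\operatorname{tr}JR_i\lesssim\sqrt t\,n.$$
The derivative in $\vartheta$ is therefore $\lesssim nt^{3/2}=n^{-1/8}$. For small $\tau$, Steps 1 and 2 together change $\mathbf EF$ by $o(1)$.

*Step 3: conclusion.* Condition on $X_0$, and apply Theorem 13 to $H(X_0)$ with $T=tN/(2n)$. The bound on the Stieltjes transform holds w.o.p. by Proposition 6. By Markov's inequality, the norm bound fails with probability $o(n^{-k})$ if $C$ is large, which is enough since $|F|\ll n^k$.

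For the gaps, center the window at $\mu_{n+i}(H(X_0))$. Free convolution moves quantiles by $O(\sqrt T)$, so the required quantile lies in the window.

It remains to identify the scaling. Let $m_{\rm fc}$ be the Stieltjes transform of $\rho_{\rm fc}$. Then $m_{\rm fc}(E)$ equals the Stieltjes transform of $H(X_0)$ at $E+Tm_{\rm fc}(E)$. This point is within $\sqrt T$ of $E$ and has imaginary part $\gg T$. Proposition 6 gives
$$N\rho_{\rm fc}(E)=(1+o(1))\,2pE\rho_y(E^2),$$
and likewise at the quantile, which is $\sqrt{\gamma_i}+o(1)$. The factor $1+o(1)$ is harmless, since $f$ is uniformly continuous and can be dominated by another test function.

This proves (i). It also shows that the gap statistics of every admissible ensemble, including the Gaussian one, are within $o(1)$ of the same GOE or GUE quantity, which proves (ii). ∎

## References

[A] A. Aggarwal, Bulk universality for generalized Wigner matrices with few moments, *Probab. Theory Related Fields* 173 (2019).

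[AGKW] M. Aizenman, F. Germinet, A. Klein and S. Warzel, On Bernoulli decompositions for random variables, concentration bounds, and spectral localization, *Probab. Theory Related Fields* 143 (2009).

[BS] Z. Bai and J. Silverstein, *Spectral Analysis of Large Dimensional Random Matrices*, 2nd ed., Springer, 2010.

[BGM] F. Benaych-Georges and A. Maltsev, Fluctuations of linear statistics of half-heavy-tailed random matrices, arXiv:1410.5624.

[BEKYY] A. Bloemendal, L. Erdős, A. Knowles, H.-T. Yau and J. Yin, Isotropic local laws for sample covariance and generalized Wigner matrices, *Electron. J. Probab.* 19 (2014).

[BEYY] P. Bourgade, L. Erdős, H.-T. Yau and J. Yin, Fixed energy universality for generalized Wigner matrices, *Comm. Pure Appl. Math.* 69 (2016).

[BH] P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

[BM] P. Bourgade and K. Mody, Gaussian fluctuations of the determinant of Wigner matrices, *Electron. J. Probab.* 24 (2019).

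[BL] H. Brascamp and E. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).

[DY] X. Ding and F. Yang, A necessary and sufficient condition for edge universality at the largest singular values of covariance matrices, *Ann. Appl. Probab.* 28 (2018).

[ESYY] L. Erdős, B. Schlein, H.-T. Yau and J. Yin, The local relaxation flow approach to universality of the local statistics for random matrices, arXiv:0911.3687.

[EY] L. Erdős and H.-T. Yau, Gap universality of generalized Wigner and β-ensembles, *J. Eur. Math. Soc.* 17 (2015).

[J] K. Johansson, Universality for certain Hermitian Wigner matrices under weak moment conditions, arXiv:0910.4467.

[KY] A. Knowles and J. Yin, Eigenvector distribution of Wigner matrices, *Probab. Theory Related Fields* 155 (2013).

[LLM] B. Landon, P. Lopatto and J. Marcinek, Comparison theorem for some extremal eigenvalue statistics, *Ann. Probab.* 48 (2020).

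[LS] B. Landon and P. Sosoe, Applications of mesoscopic CLTs in random matrix theory, *Ann. Appl. Probab.* 30 (2020).

[LSY] B. Landon, P. Sosoe and H.-T. Yau, Fixed energy universality of Dyson Brownian motion, *Adv. Math.* 346 (2019).

[LaY] B. Landon and H.-T. Yau, Convergence of local statistics of Dyson Brownian motion, *Comm. Math. Phys.* 355 (2017).

[LSc] J. O. Lee and K. Schnelli, Local law and Tracy–Widom limit for sparse random matrices, *Probab. Theory Related Fields* 171 (2018).

[LeY] J. O. Lee and J. Yin, A necessary and sufficient condition for edge universality of Wigner matrices, *Duke Math. J.* 163 (2014).

[PY] N. Pillai and J. Yin, Universality of covariance matrices, *Ann. Appl. Probab.* 24 (2014).

[TV1] T. Tao and V. Vu, Random covariance matrices: Universality of local statistics of eigenvalues, *Ann. Probab.* 40 (2012), 1285–1315.

[TV2] T. Tao and V. Vu, Random matrices: Localization of the eigenvalues and the necessity of four moments, *Acta Math. Vietnam.* 36 (2011).

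[W] K. Wang, Random covariance matrices: Universality of local statistics of eigenvalues up to the edge, *Random Matrices Theory Appl.* 1 (2012).

[Y] K. Yang, Local correlation and gap statistics under Dyson Brownian motion for covariance matrices, arXiv:1705.00126.
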